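\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ha}{\mathscr H^\alpha}
\newcommand{\Hc}{\mathscr H^\alpha_\infty}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}

\title[Stein's maximal principle for Hausdorff measures]{Stein's maximal principle: from Lebesgue measure to Hausdorff measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

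\begin{document}

\begin{abstract}
Stein's maximal principle of 1961 shows that, for operators commuting with translations, almost everywhere convergence forces a weak type inequality. We prove it for Hausdorff measures, with no loss in any exponent. It follows that the size of the divergence sets of the Schr\"odinger and wave equations is determined by a Fourier decay rate, and that the dimension formula conjectured by Barcel\'o, Bennett, Carbery and Rogers for the wave equation fails for every $d\ge6$.
\end{abstract}
\maketitle

\section{Introduction}

Given a sequence $(T_j)$ of linear operators with values in functions on $\R^d$ or $\T^d$, write
\[
T^*f(x)=\sup_j|T_jf(x)|.
\]
The usual way to prove that $T_jf$ converges almost everywhere is to bound $T^*$. The following theorem of Stein \cite{S} shows that there is often no other way. Here and below $\lambda$ stands for Lebesgue measure.

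\begin{theorem}[Maximal principle]\label{thm:stein}
Let $1\le p\le2$ and let $T_j$ be bounded operators on $L^p(\T^d)$ which commute with translations. If $T^*f<\infty$ almost everywhere for every $f\in L^p(\T^d)$, then there is $C$ such that for all $f$ and all $a>0$
\[
\lambda(\{T^*f>a\})\le C(\|f\|_p/a)^p.
\]
\end{theorem}

A finer question is how large the exceptional set can be in the sense of Hausdorff dimension. For the convergence of solutions of dispersive equations to their initial data, it was raised by Sj\"ogren and Sj\"olin \cite{SS} and by Barcel\'o, Bennett, Carbery and Rogers \cite{BBCR}. Upper bounds come from maximal inequalities with respect to $\alpha$-dimensional measures; see \cite{BBCR,LR1,DZ} and, for the wave equation, \cite{HKL,DHL}.

The converse has been missing. As Eceizabarrena and Ponce-Vanegas point out \cite[Section 2.1]{EP2}, for $\alpha<d$ no maximal principle has been available to turn a counterexample to such an inequality into a divergent solution. Lower bounds have therefore been proved one at a time, by building a solution and computing the dimension of an explicit limsup set \cite{LR2,LP,EL,EP1,EP2}. The articles \cite{EP1,EP2} do this with mass transference for rectangles. For Fourier series, the mass transference principle of Beresnevich and Velani \cite{BV} was used earlier in \cite{BH}. In all these arguments one needs to know the shape of the set on which the operator is large.

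Our starting point is a theorem of Koivusalo and Rams \cite{KR} in which shapes play no role. Suppose that the balls $B_i\subset[0,1]^d$ have a limsup set of full measure, and that the open sets $E_i\subset B_i$ satisfy
\begin{equation}\label{eq:KR}
\Hc(E_i)\ge\lambda(B_i),
\end{equation}
where $\Hc$ is the Hausdorff content. Then $\limsup E_i$ has Hausdorff dimension at least $\alpha$. Versions for Hausdorff measure are due to Zhong \cite{Z} and He \cite{He}. We observe that \emph{every} open set carries a family of cubes satisfying \eqref{eq:KR} whose total volume is at least a constant times its content. Stein's argument can be run on these cubes, and the outcome transferred back to the set.

In this article we use this to prove Theorem \ref{thm:stein} for the Hausdorff measure $\Ha$, $0<\alpha<d$, with $\Hc$ in the weak type inequality. For every translation invariant dispersive equation it follows that the sufficient condition for convergence used in \cite{BBCR} is also necessary, endpoints included. For the Schr\"odinger and wave equations we then express the critical regularity through the decay of Fourier transforms of measures over the paraboloid and the cone. The relation between such decay and maximal inequalities is the subject of recent work of Harris \cite{H2}; our contribution is the passage from inequalities to divergent solutions.

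For the wave equation in $\R^d$, $d\ge3$, with data in $H^s$, $1/2<s\le d/2$, it was conjectured in \cite{BBCR} (see also \cite{HKL}) that the largest dimension of a divergence set is
\begin{equation}\label{eq:conj}
\max\{d-2s,\ d+2-4s\}.
\end{equation}
This is correct for $s>(d+1)/4$ \cite{BBCR}, and Ham, Ko and Lee \cite{HKL} proved it for $d=3$. We show that it is false whenever $d\ge6$ and $3/4<s<(d-1)/4$. We do not determine the true value in this range.

Section \ref{sec:content} contains the facts about Hausdorff content that we need, the main one being the covering statement Proposition \ref{prop:cover}. In Section \ref{sec:results} we state the results, and show by an example that translation invariance cannot be dropped. The maximal principle is proved in Sections \ref{sec:limsup}--\ref{sec:function}, and its consequences in Sections \ref{sec:averages}--\ref{sec:cone}.

\section{Hausdorff content}\label{sec:content}

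Throughout, $0<\alpha<d$. Diameters and the open balls $B_r(x)$ refer to the maximum norm $|\cdot|_\infty$, while $|\cdot|$ is the Euclidean norm. Cubes are half-open with sides parallel to the axes, $\ell(Q)$ is the side of $Q$, and $Q_0=[0,1)^d$. We write $A\lesssim B$ if $A\le CB$ with a constant depending only on fixed data, such as dimensions and exponents.

The \emph{Hausdorff content}
\[
\Hc(E)=\inf\Big\{\sum_i(\diam A_i)^\alpha\ \Big|\ E\subset\bigcup_iA_i\Big\}
\]
is countably subadditive and has the same null sets as $\Ha$. Comparing volumes shows that $\Hc(Q)=\ell(Q)^\alpha$ for a cube $Q$.

We call a finite Borel measure $\mu$ on a Euclidean space an \emph{$\alpha$-measure} if $\mu(B_r(x))\le r^\alpha$ for all $x$ and $r$, and denote its mass by $\|\mu\|$. Such a measure satisfies $\mu(E)\le\Hc(E)$. In the other direction we have Frostman's lemma; see \cite[Section II]{C}, \cite[Theorem 8.8]{M} or \cite[Proposition 2.1]{KR}.

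\begin{lemma}\label{lem:frostman}
There is $\kappa_1\in(0,1]$ such that every bounded Borel set $E\subset\R^d$ has a compact subset supporting an $\alpha$-measure of mass $\kappa_1\Hc(E)$.
\end{lemma}

The next lemma identifies two ways of writing a maximal inequality.

\begin{lemma}\label{lem:kolm}
Let $F\ge0$ be a Borel function on a cube $Q$. The best constants in the inequalities
\begin{gather*}
\Hc(\{x\in Q\mid F(x)>a\})\le (A/a)^2\quad\text{for all }a>0,\\
\int F\,d\mu\le A'\|\mu\|^{1/2}\quad\text{for all $\alpha$-measures $\mu$ on $Q$}
\end{gather*}
satisfy $A'/2\le A\le\kappa_1^{-1/2}A'$.
\end{lemma}

\begin{proof}
For any finite measure $\mu$ with $\mu(\{F>a\})\le(A/a)^2$ for all $a$, we have
\begin{equation}\label{eq:kolm}
\int F\,d\mu\le\int_0^\infty\min\{\|\mu\|,(A/a)^2\}\,da=2A\|\mu\|^{1/2}.
\end{equation}
This gives the first bound. For the second, take the measure $\mu$ of Lemma \ref{lem:frostman} on $\{F>a\}$ and note that $a\|\mu\|\le A'\|\mu\|^{1/2}$.
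\end{proof}

We now find cubes satisfying \eqref{eq:KR} for an arbitrary open set.

\begin{lemma}\label{lem:hull}
Let $V\subset\R^d$ be open with $V\cap Q_0\ne\emptyset$. There are finitely many disjoint dyadic cubes $D_i\subset Q_0$ such that
\[
\Hc(V\cap D_i)\ge\lambda(D_i)\quad\text{for all $i$,}\qquad\sum_i\lambda(D_i)\ge2^{-d-1}\Hc(V\cap Q_0).
\]
\end{lemma}

\begin{proof}
Call a dyadic cube $D\subset Q_0$ heavy if $\Hc(V\cap D)\ge\lambda(D)$. If $Q_0$ is heavy, we take $Q_0$ alone. Assume it is not. A dyadic cube contained in $V\cap Q_0$ is heavy, so the maximal heavy cubes cover $V\cap Q_0$. They are disjoint. The parent of a maximal heavy cube $D$ is not heavy, whence $\Hc(V\cap D)\le2^d\lambda(D)$. By subadditivity the maximal heavy cubes have total volume at least $2^{-d}\Hc(V\cap Q_0)$, and finitely many of them account for half of this.
\end{proof}

A set of Lebesgue measure $h$ has about $1/h$ translates which fill a fixed proportion of the unit cube. This is the covering lemma behind Theorem \ref{thm:stein}, and the same is true for content. The last step of the proof is one level of the construction in \cite{KR}. Random translates and content are also linked in \cite{FJJS}.

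\begin{proposition}\label{prop:cover}
There is $\kappa_2>0$ with the following property. Let $V\subset\R^d$ be open, let $Q$ be a cube, and suppose that $h=\Hc(V\cap Q)>0$. Then there are $m\le2^{d+2}\ell(Q)^\alpha/h$ vectors $y_1,\dots,y_m$ such that
\[
\Hc\Big(Q\cap\bigcup_{l=1}^m(V+y_l)\Big)\ge\kappa_2\,\ell(Q)^\alpha.
\]
\end{proposition}

\begin{proof}
By scaling we may take $Q=Q_0$. Let $G$ be the union of the cubes $D_i$ of Lemma \ref{lem:hull}, and put $m=\lceil1/\lambda(G)\rceil\le2^{d+2}/h$. Pick $y_1,\dots,y_m$ independently and uniformly from $[-1,1]^d$. A given point of $Q_0$ lies in none of the sets $G+y_l$ with probability
\[
(1-2^{-d}\lambda(G))^m\le\exp(-2^{-d}).
\]
We can therefore fix the $y_l$ so that the cubes $D_i+y_l\subset[-1,2)^d$ cover a set of measure at least $\theta=1-\exp(-2^{-d})$. By the Vitali covering lemma there are disjoint cubes $B_1,\dots,B_n$ among them with $\sum_i\lambda(B_i)\ge3^{-d}\theta$.

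Let $U=\bigcup_l(V+y_l)$. As $\Hc(U\cap B_i)\ge\lambda(B_i)$, Lemma \ref{lem:frostman} provides an $\alpha$-measure $\eta_i$ on $U\cap B_i$ of mass $\kappa_1\lambda(B_i)$. Put $\nu=\sum_i\eta_i$, and consider a ball $B_r(x)$ with $r\le1$. The cubes $B_i$ of side at most $r$ which meet it lie in $B_{2r}(x)$, so together they carry mass at most $(4r)^d$. Each of the larger cubes which meets it contains a cube of side $r$ lying in $B_{2r}(x)$. Thus there are at most $4^d$ of those, and each gives the ball mass at most $r^\alpha$. Hence
\[
\nu(B_r(x))\le2\cdot4^dr^\alpha,
\]
which also holds for $r>1$ since $\|\nu\|\le3^d$. It follows that
\[
\Hc(U\cap[-1,2)^d)\ge\frac{\|\nu\|}{2\cdot4^d}\ge\frac{\kappa_1\theta}{2\cdot12^d}.
\]
One of the $3^d$ unit cubes forming $[-1,2)^d$ meets $U$ in at least $3^{-d}$ times this content. Adding a common vector to all $y_l$, we move that cube to $Q_0$.
\end{proof}

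\section{Statement of results}\label{sec:results}

Let $X$ be a complex Banach space of type $p\in[1,2]$. This means that
\[
\mathbb E\Big\|\sum_i\varepsilon_if_i\Big\|^p\lesssim\sum_i\|f_i\|^p
\]
for finite sums with independent random signs $\varepsilon_i$. For instance, $L^p$ has type $p$ and a Hilbert space has type $2$. Let $\tau_y$, $y\in\R^d$, be linear isometries of $X$ which preserve a dense subspace $X_0$.

For $j\ge1$ and $f\in X$, let $T_jf$ be a Borel function on $\R^d$, depending linearly on $f$ up to $\Ha$-null sets. We assume the following.
\begin{itemize}
\item[(A1)] If $f\in X_0$, then $T_jf$ is continuous and $T_j(\tau_yf)(x)=T_jf(x-y)$ for all $x,y$.
\item[(A2)] For each $j$ there is $C_j$ such that for all $f\in X$, $a>0$ and unit cubes $Q$,
\[
\Hc(\{x\in Q\mid|T_jf(x)|>a\})\le C_j(\|f\|/a)^p.
\]
\end{itemize}
Condition (A2) replaces the boundedness of the individual operators in Theorem \ref{thm:stein}. It is automatic if $\sup_x|T_jf(x)|\le C_j'\|f\|$. Operators on $\T^d$ are included by regarding their values as periodic functions.

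Our main result is a dichotomy.

\begin{theorem}\label{thm:main}
Under these assumptions exactly one of the following holds.
\begin{itemize}
\item[(a)] There is $C$ such that for all $f\in X$, $a>0$ and unit cubes $Q$,
\begin{equation}\label{eq:weak}
\Hc(\{x\in Q\mid T^*f(x)>a\})\le C(\|f\|/a)^p.
\end{equation}
\item[(b)] There is $f\in X$ such that $\{T^*f=\infty\}$ has non-$\sigma$-finite $\Ha$ measure in every ball.
\end{itemize}
In particular, $T^*f$ is finite $\Ha$-almost everywhere for every $f\in X$ if and only if \eqref{eq:weak} holds.
\end{theorem}

We turn to dispersive equations. Write $e(\theta)=\exp(2\pi i\theta)$. For a continuous function $\phi\colon\R^d\to\R$, let
\[
U_tf(x)=\int\hat f(\xi)\,e(x\cdot\xi+t\phi(\xi))\,d\xi.
\]
Each $U_t$ is an isometry of the Sobolev space $H^s=H^s(\R^d)$. The choice $\phi(\xi)=|\xi|^2$ gives the Schr\"odinger equation, and $\phi(\xi)=|\xi|$ gives solutions of the wave equation. Denote by $H_0$ the space of $f\in L^2$ for which $\hat f$ has compact support. For such $f$ the function $U_tf(x)$ is continuous in $(x,t)$.

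For general $f\in H^s$, let $u_r(x,t)$ be the average of $U_tf$ over $B_r(x)$, and put
\[
u(x,t)=\lim_{r\to0}u_r(x,t)
\]
whenever the limit exists. If $s>(d-\alpha)/2$, then for each $t$ it exists $\Ha$-almost everywhere (Lemma \ref{lem:precise}). The \emph{divergence set} of $f$ along a sequence $t_j\to0$ consists of the points $x$ where $u(x,t_j)$ does not converge to $u(x,0)$, or where one of these values is undefined.

\begin{theorem}\label{thm:disp}
Let $s>(d-\alpha)/2$. The following are equivalent.
\begin{itemize}
\item[(i)] For every $f\in H^s$ and every sequence $t_j\to0$ in $(0,1]$, the divergence set is $\Ha$-null.
\item[(ii)] For all $f\in H_0$ and all $\alpha$-measures $\mu$ on $Q_0$,
\[
\int\sup_{0\le t\le1}|U_tf|\,d\mu\lesssim\|\mu\|^{1/2}\|f\|_{H^s}.
\]
\item[(iii)] For every $f\in H^s$ and $\Ha$-almost every $x$, the function $t\mapsto u(x,t)$ is defined and continuous on all of $[0,1]$.
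\end{itemize}
If they fail, there are $f\in H^s$ and $t_j\to0$ such that $\limsup_j|u(x,t_j)|=\infty$ on a set which has non-$\sigma$-finite $\Ha$ measure in every ball.
\end{theorem}

That (ii) implies convergence is the standard argument of \cite{BBCR}. The new part is that (i) implies (ii).

Let $s_\phi(\alpha)$ be the infimum of the numbers $s>(d-\alpha)/2$ for which these conditions hold. Let $\beta_\phi(\alpha)$ be the supremum of the numbers $\beta$ such that
\begin{equation}\label{eq:decay}
\int_{1/2\le|\xi|\le2}|\hat\nu(R\xi,R\phi(\xi))|^2\,d\xi\lesssim R^{-\beta}\|\nu\|
\end{equation}
for all $R\ge1$ and all $\alpha$-measures $\nu$ on $[-1,1]^{d+1}$.

\begin{theorem}\label{thm:decay}
For $\phi(\xi)=|\xi|^2$ and for $\phi(\xi)=|\xi|$ we have
\[
s_\phi(\alpha)=\frac{d-\beta_\phi(\alpha)}2.
\]
\end{theorem}

\begin{theorem}\label{thm:wave}
Let $\phi(\xi)=|\xi|$ and $d\ge3$. For every integer $0\le k\le d-3$,
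\[
2s_\phi(\alpha)\ge d-\alpha+\frac{\min\{2\alpha-d-1,\ \alpha-k\}}{d+1-k}.
\]
\end{theorem}

\begin{corollary}\label{cor:wave}
Let $\phi(\xi)=|\xi|$, $d\ge6$ and $3/4<s<(d-1)/4$. There are $f\in H^s$ and $t_j\to0$ such that $\limsup_j|u(x,t_j)|=\infty$ on a set of Hausdorff dimension strictly larger than \eqref{eq:conj}.
\end{corollary}

\begin{remark}
By Theorem \ref{thm:decay}, any counterexample to \eqref{eq:decay} over the paraboloid yields a divergent Schr\"odinger solution with the corresponding exponents. For the examples of Du \cite{D} this is the main result of \cite{EP2}, proved there by an explicit construction with Gauss sums.

The measures behind Theorem \ref{thm:wave} belong to a known family. Lattice examples for Fourier decay appear in \cite{LR1} for the sphere and in \cite{H1} for the cone, the latter corresponding to $k=0$. The use of an intermediate subspace comes from \cite{DKWZ,D}. To our knowledge, divergent solutions of the wave equation have not been obtained from such examples before.
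\end{remark}

\begin{example}
Translation invariance cannot be omitted, even when $X=\mathbb C$. Let $\alpha\le d-1$, and let $\psi_j\colon\R^d\to[0,1]$ be continuous functions with disjoint supports such that $\psi_j=1$ on the hyperplane $\{x_1=2^{-j}\}$. The operators $T_jf=jf\psi_j$ satisfy (A2), and $T^*f$ is finite everywhere. However, for $f=1$ the set $Q_0\cap\{T^*f>a\}$ contains a $(d-1)$-dimensional unit cube for every $a$, so its content equals $1$. Thus neither (a) nor (b) holds. For Lebesgue measure, finiteness of $T^*f$ alone makes the measure of these level sets tend to zero.
\end{example}

To prove Theorem \ref{thm:main} we suppose that \eqref{eq:weak} fails. Proposition \ref{prop:cover} gives many functions of small total norm whose level sets have large content in all small cubes. We put a measure on a Cantor subset of the limsup of these level sets. Finally, as in \cite{S}, we add the functions with random coefficients.

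\section{Construction of the limsup set}\label{sec:limsup}

We first reduce \eqref{eq:weak} to the subspace $X_0$.

\begin{lemma}\label{lem:series}
Suppose that $f=\sum_kg_k$ with $g_k\in X_0$ and $\|g_k\|=O(2^{-k})$. Then for every $j$ we have $T_jf=\sum_kT_jg_k$ outside an $\Ha$-null set. Moreover, if \eqref{eq:weak} holds for $Q=Q_0$ and all $f\in X_0$, then alternative \textup{(a)} holds.
\end{lemma}

\begin{proof}
Let $h_k=f-g_1-\dots-g_k$, so that $\|h_k\|=O(2^{-k})$. By (A2), in any unit cube the contents of the sets $\{|T_jh_k|>1/k\}$ are summable in $k$. Hence the limsup of these sets is null, and $T_jh_k\to0$ outside it.

For the second claim, (A1) extends \eqref{eq:weak} to all unit cubes when $f\in X_0$. Write a general $f$ as $\sum_{k\ge1}g_k$ with $g_k\in X_0$ and $\|g_k\|\le5\cdot4^{-k}\|f\|$. Up to a null set, $\{T^*f>a\}$ is contained in $\bigcup_k\{T^*g_k>2^{-k}a\}$. It remains to add up the contents.
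\end{proof}

From now until the end of Section \ref{sec:function} we assume that (a) fails. A dyadic cube has \emph{generation} $k$ if its side is $2^{-k}$.

\begin{lemma}\label{lem:Uk}
For every $k\ge1$ there is a finite family $(f_i)_{i\in I_k}$ in $X_0$ with
\[
\sum_{i\in I_k}\|f_i\|^p\le8^{-k}
\]
such that the open set $W_k=\bigcup_{i\in I_k}\{T^*f_i>k\}$ satisfies
\begin{equation}\label{eq:dense}
\Hc(W_k\cap Q)\ge\kappa_2\,\ell(Q)^\alpha
\end{equation}
for every dyadic cube $Q\subset[-k,k)^d$ of generation $k$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. By Lemma \ref{lem:series} and homogeneity there is $g\in X_0$ such that $V=\{T^*g>k\}$ satisfies
\[
\|g\|^p<\varepsilon\,\Hc(V\cap Q_0).
\]
The set $V$ is open by (A1). Some dyadic cube $Q'\subset Q_0$ of generation $k$ has $\Hc(V\cap Q')\ge2^{-kd}\Hc(V\cap Q_0)$. Proposition \ref{prop:cover} gives $m$ translates of $V$ whose union has content at least $\kappa_2\ell(Q')^\alpha$ in $Q'$, where
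\[
m\|g\|^p\le2^{d+2}2^{kd}\varepsilon.
\]
Translate this configuration to each of the $(2k2^k)^d$ cubes $Q$ in the statement. Since $V+y=\{T^*(\tau_yg)>k\}$ and $\|\tau_yg\|=\|g\|$, we can take for $f_i$ the corresponding translates of $g$. The sum of the numbers $\|f_i\|^p$ is at most $\varepsilon$ times a quantity depending only on $k$ and $d$, so a small $\varepsilon$ completes the proof.
\end{proof}

We take the index sets $I_k$ to be disjoint, and put
\[
W=\limsup_{k\to\infty}W_k.
\]

\section{Construction of the mass distribution}\label{sec:mass}

The construction in this section is a dyadic variant of the one in \cite{KR}. Conditions like \eqref{eq:dense} go back to Falconer \cite{F}.

\begin{lemma}\label{lem:measure}
For every dyadic cube $Q^*$ there is a probability measure $\mu$, supported on a compact subset of $\overline{Q^*}\cap W$, which vanishes on all sets of $\sigma$-finite $\Ha$ measure.
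\end{lemma}

\begin{proof}
We define integers $n_0<k_1<n_1<k_2<\dots$ and probability measures $\mu_m$ whose densities are constant on dyadic cubes of generation $n_m$. Let $n_0$ be the generation of $Q^*$, and let $\mu_0$ be the normalized Lebesgue measure on $Q^*$.

Suppose that $\mu_{m-1}$ is defined, and let $\rho$ be the maximum of its density. Put $\kappa_3=(\kappa_1\kappa_2)^{-1}$. As $\alpha<d$, we can choose $k_m>\max\{n_{m-1},0\}$ such that $Q^*\subset[-k_m,k_m)^d$ and
\begin{equation}\label{eq:km}
\kappa_3\,\rho\,2^{-k_m(d-\alpha)}\le1/m.
\end{equation}
For each dyadic cube $Q\subset Q^*$ of generation $k_m$, Lemma \ref{lem:frostman} and \eqref{eq:dense} give a probability measure $\eta_Q$, supported on a compact set $K_Q\subset W_{k_m}\cap Q$, such that
\begin{equation}\label{eq:eta}
\eta_Q(D)\le\kappa_3\,(\ell(D)/\ell(Q))^\alpha\quad\text{for all dyadic cubes }D.
\end{equation}
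Choose $n_m>k_m$ so large that every dyadic cube of generation $n_m$ meeting one of the sets $K_Q$ has its closure in $W_{k_m}$. Define $\mu_m$ by spreading the mass $\mu_{m-1}(Q)\eta_Q(D)$ uniformly over each dyadic cube $D\subset Q$ of generation $n_m$.

The supports of the measures $\mu_m$ decrease, and for $m\ge1$ the $m$-th one lies in $W_{k_m}$. Thus a weak accumulation point $\mu$ of the sequence is supported on a compact subset of $\overline{Q^*}\cap W$.

Let $D$ be a dyadic cube whose generation is between $k_m$ and $k_{m+1}$. Then $\mu_{m'}(D)=\mu_m(D)$ for all $m'\ge m$, and we claim that
\begin{equation}\label{eq:small}
\mu_m(D)\le\ell(D)^\alpha/m.
\end{equation}
If the generation is at most $n_m$, this follows from \eqref{eq:km}, \eqref{eq:eta} and $\mu_{m-1}(Q)\le\rho\,\ell(Q)^d$. After generation $n_m$, each subdivision multiplies the left side of \eqref{eq:small} by $2^{-d}$ and the right side by $2^{-\alpha}$, so the claim persists.

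An open ball of radius $r\in[2^{-n-1},2^{-n})$ meets at most $3^d$ dyadic cubes of generation $n$. Hence \eqref{eq:small} gives
\[
\lim_{r\to0}\ \sup_x\frac{\mu(B_r(x))}{r^\alpha}=0.
\]
Therefore $\mu(A)\le\varepsilon\Ha(A)$ for every $\varepsilon>0$ and every set $A$, and the lemma follows.
\end{proof}

\section{Construction of the divergent function}\label{sec:function}

Let $\omega=(\omega_i)$ be independent random variables, uniformly distributed in $[-1,1]$, and put
\[
g_k=\sum_{i\in I_k}\omega_if_i.
\]
Conditioning on the numbers $|\omega_i|$ and using that $X$ has type $p$, we get $\mathbb E\|g_k\|^p\lesssim8^{-k}$. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:gk}
\|g_k\|\le4^{-k/p}\le2^{-k}\quad\text{for all large }k.
\end{equation}

Let $\mathcal N$ be the Borel set of pairs $(\omega,x)$ for which all the series
\[
Z_j(\omega,x)=\sum_kT_jg_k(x),\qquad j\ge1,
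\]
converge and $\sup_j|Z_j(\omega,x)|<\infty$. We claim that
\begin{equation}\label{eq:null}
\mathbb P((\omega,x)\in\mathcal N)=0\quad\text{for every }x\in W.
\end{equation}
Indeed, fix $L>0$ and some $k$ with $x\in W_k$. There are $i\in I_k$ and $j$ with $|T_jf_i(x)|>k$. Fix all coordinates of $\omega$ except $\omega_i$. Convergence of $Z_j$ does not depend on $\omega_i$, and if it converges then
\[
Z_j(\omega,x)=\omega_iT_jf_i(x)+b
\]
with $b$ independent of $\omega_i$. So the probability that $Z_j$ converges and $|Z_j|\le L$ is at most $L/k$. Since $k$ can be arbitrarily large, the event that all the series converge and are bounded by $L$ has probability zero. Letting $L\to\infty$ gives \eqref{eq:null}.

Lemma \ref{lem:measure} provides countably many measures $\mu$ on $W$, one for each dyadic cube. By \eqref{eq:null} and Fubini's theorem we can fix $\omega$ satisfying \eqref{eq:gk} such that each of them gives zero mass to $\{x\mid(\omega,x)\in\mathcal N\}$. Let $f=\sum_kg_k$. By Lemma \ref{lem:series}, outside an $\Ha$-null set all the series converge and $Z_j(\omega,x)=T_jf(x)$. Hence $T^*f=\infty$ almost everywhere with respect to each $\mu$. Every ball contains the support of one of these measures, so (b) holds.

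Finally, (a) implies that $\{T^*f=\infty\}$ is $\Ha$-null for every $f$, so the alternatives exclude each other. This proves Theorem \ref{thm:main}.

\section{Estimating averages of solutions}\label{sec:averages}

In this section $s>(d-\alpha)/2$. For $J\subset[0,1]$, let $K(J)\in[0,\infty]$ be the best constant in
\[
\int\sup_{t\in J}|U_tf|\,d\mu\le K(J)\|\mu\|^{1/2}\|f\|_{H^s},
\]
where $f\in H_0$ and $\mu$ is an $\alpha$-measure on $Q_0$. By translating and splitting $\mu$, we can replace $Q_0$ by any bounded set at the cost of a constant factor. The following lemma is standard, but we prove it in the form that we need.

\begin{lemma}\label{lem:precise}
We have $K(\{t\})<\infty$ for every $t$. If $K(J)<\infty$, then for all $f\in H^s$ and all $\alpha$-measures $\mu$ on a unit cube,
\begin{equation}\label{eq:avg}
\int\sup_{t\in J}\,\sup_{0<r\le1}|u_r(x,t)|\,d\mu(x)\lesssim K(J)\|\mu\|^{1/2}\|f\|_{H^s}.
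\end{equation}
Moreover, for $\Ha$-almost every $x$ the averages $u_r(x,t)$ converge as $r\to0$, uniformly in $t\in J$.
\end{lemma}

\begin{proof}
For $g\in H_0$ write $\int|g|\,d\mu=\int gh\,d\mu=\int\hat g\,G\,d\xi$, where $|h|=1$ and $G(\xi)=\int h(x)e(x\cdot\xi)\,d\mu(x)$. Majorizing the indicator of a ball by a Gaussian, we get
\[
\int_{|\xi|\le R}|G|^2\,d\xi\lesssim\iint R^d\exp(-\pi R^2|x-y|^2)\,d\mu(x)\,d\mu(y)\lesssim R^{d-\alpha}\|\mu\|.
\]
As $2s>d-\alpha$, summing over dyadic $R$ gives $\int|G|^2(1+|\xi|^2)^{-s}d\xi\lesssim\|\mu\|$. The Cauchy--Schwarz inequality with $g=U_tf$ proves the first claim.

Now let $f\in H_0$, and let $r(x)\in(0,1]$ be a Borel function. Let $\nu$ be the measure obtained by integrating, with respect to $d\mu(x)$, the normalized Lebesgue measure on $B_{r(x)}(x)$. It has the same mass as $\mu$ and bounded support. If $|x-z|_\infty\ge2\rho$, then $B_{r(x)}(x)$ can meet $B_\rho(z)$ only when $r(x)\ge|x-z|_\infty/2$. Hence
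\[
\nu(B_\rho(z))\lesssim\int\min\{1,(\rho/|x-z|_\infty)^d\}\,d\mu(x)\lesssim\rho^\alpha\sum_{l\ge0}2^{l(\alpha-d)}\lesssim\rho^\alpha.
\]
So a constant multiple of $\nu$ is an $\alpha$-measure, and
\[
\int\sup_{t\in J}|u_{r(x)}(x,t)|\,d\mu(x)\le\int\sup_{t\in J}|U_tf|\,d\nu\lesssim K(J)\|\mu\|^{1/2}\|f\|_{H^s}.
\]
This gives \eqref{eq:avg} for $f\in H_0$. For fixed $x,t,r$ the number $u_r(x,t)$ depends continuously on $f\in L^2$, so Fatou's lemma extends \eqref{eq:avg} to $H^s$.

For $f\in H^s$ consider the Borel function
\[
O_f(x)=\limsup_{r,r'\to0}\ \sup_{t\in J}|u_r(x,t)-u_{r'}(x,t)|.
\]
It vanishes when $f\in H_0$, and so $O_f=O_{f-g}$ for all $g\in H_0$. By \eqref{eq:avg} and density, $\int O_f\,d\mu=0$ for every $\alpha$-measure $\mu$ on a unit cube. By Lemma \ref{lem:frostman}, the set $\{O_f>0\}$ is $\Ha$-null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disp}]
Each $u_r(x,t)$ is continuous in $t$, so Lemma \ref{lem:precise} with $J=[0,1]$ shows that (ii) implies (iii). Clearly (iii) implies (i). It remains to deduce the last assertion of the theorem from the failure of (ii).

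Suppose that $K([0,1])=\infty$. The operators $U_t$ form a group of isometries of $H^s$ preserving $H_0$, so
\[
K([0,1])\le nK([0,1/n])\quad\text{for all }n\ge1.
\]
Thus $K([0,1/n])=\infty$. By continuity in $t$ and monotone convergence, there is a finite set $J_n\subset(0,1/n)$ with $K(J_n)\ge n$. Enumerate $\bigcup_nJ_n$ as a sequence $t_j\to0$.

We apply Theorem \ref{thm:main} with $X=H^s$, $X_0=H_0$, $p=2$ and the usual translations. Put $T_jf(x)=u(x,t_j)$ where this is defined, and $T_jf(x)=0$ elsewhere. Condition (A1) is clear. Linearity up to null sets and (A2) follow from Lemmas \ref{lem:precise} and \ref{lem:kolm}. Since $K(\{t_j\mid j\ge1\})=\infty$, Lemma \ref{lem:kolm} shows that (a) fails, and so (b) holds. After removing the null set where some $u(x,t_j)$ is undefined, we obtain the required set.
\end{proof}

\section{Projecting from space-time}\label{sec:projection}

Here we prove Theorem \ref{thm:decay}. In view of Theorem \ref{thm:disp}, the task is to compare (ii) with \eqref{eq:decay}. We make no claim of novelty for this comparison. One direction is classical and uses the time localization of Lee \cite{L}; see \cite{LR1,DZ}. For the other, see \cite{H2}. We include both so that the proof is complete.

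Testing \eqref{eq:decay} on a multiple of Lebesgue measure on a ball of radius $c/R$, with $c$ small, shows that $\beta_\phi(\alpha)\le\alpha$.

\subsection*{The upper bound for $s_\phi(\alpha)$}
Assume \eqref{eq:decay} for some $\beta$, and let $s>(d-\beta)/2$. We verify (ii). Frequencies $|\xi|\le1$ contribute at most a constant times $\|\mu\|\|f\|_2$, and $\|\mu\|\le1$. By dyadic decomposition it is therefore enough to show that
\[
\int|U_{t(x)}f(x)|\,d\mu(x)\lesssim R^{(d-\beta)/2}\|\mu\|^{1/2}\|f\|_2
\]
when $R\ge1$, $\hat f$ is supported in $R/\sqrt2\le|\xi|\le\sqrt2R$, and $t(x)\in[0,1]$ is a Borel function. Take a smooth $\chi\ge0$, supported in $1/2\le|\xi|\le2$ and equal to $1$ for $1/\sqrt2\le|\xi|\le\sqrt2$. By the Cauchy--Schwarz inequality it suffices to prove that, whenever $|h|=1$,
\begin{equation}\label{eq:G}
\int|G(\xi)|^2\chi(\xi/R)\,d\xi\lesssim R^{d-\beta}\|\mu\|,\qquad G(\xi)=\int h(x)e(x\cdot\xi+t(x)\phi(\xi))\,d\mu(x).
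\end{equation}

Write $h$ as a combination of four functions with values in $[0,1]$. The image of an $\alpha$-measure under $x\mapsto(x,t(x))$ is an $\alpha$-measure. So for $\phi(\xi)=|\xi|$, the bound \eqref{eq:G} follows at once from \eqref{eq:decay}.

For $\phi(\xi)=|\xi|^2$, let $\mu_l$ be the restriction of $\mu$ to $\{l\le Rt(x)<l+1\}$, $l\in\Z$, and split $G=\sum_lG_l$ accordingly. The same argument with the map $x\mapsto(x,Rt(x)-l)$ gives
\[
\int|G_l(\xi)|^2\chi(\xi/R)\,d\xi\lesssim R^{d-\beta}\|\mu_l\|.
\]
If $|y|\le\sqrt d$ and $|t|\ge2\sqrt d/R$, then $|y+2t\xi|\ge|t|R/2$ on the support of $\chi(\xi/R)$. Integrating by parts $d$ times,
\[
\Big|\int e(y\cdot\xi+t|\xi|^2)\chi(\xi/R)\,d\xi\Big|\lesssim R^d(|t|R^2)^{-d}\lesssim1.
\]
When we expand $|G|^2$, the pairs with $|l-l'|\ge2\sqrt d+1$ thus contribute $O(\|\mu\|^2)$ in total. The remaining pairs contribute $O(R^{d-\beta}\sum_l\|\mu_l\|)$. This proves \eqref{eq:G}.

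\subsection*{The lower bound for $s_\phi(\alpha)$}
For $v\in\R^d$ put $\pi_v(x,t)=x-tv$. The next lemma is proved by Kaufman's method \cite{K}.

\begin{lemma}\label{lem:proj}
Let $\alpha<\gamma<d$, let $\nu$ be a $\gamma$-measure on $[-2,2]^{d+1}$, and let $F$ be a Borel subset of this cube. There is $v$ with $|v|\le1/2$ such that $\Hc(\pi_vF)\gtrsim\nu(F)$.
\end{lemma}

\begin{proof}
We have
\[
\int_{|v|\le1/2}|\pi_v(x,t)|_\infty^{-\alpha}\,dv\lesssim|(x,t)|_\infty^{-\alpha}.
\]
This is immediate if $|x|_\infty\ge|t|$, and otherwise it follows from $\alpha<d$ after taking out the factor $|t|^{-\alpha}$. Also $\int|z-z'|_\infty^{-\alpha}\,d\nu(z')\lesssim1$ for all $z$, since $\alpha<\gamma$. Hence for some $v$ the potential
\[
P(z)=\int|\pi_vz-\pi_vz'|_\infty^{-\alpha}\,d\nu(z')
\]
satisfies $\int_FP\,d\nu\lesssim\nu(F)$. So $P\lesssim1$ on a set $F'\subset F$ with $\nu(F')\ge\nu(F)/2$. If a closed set $A$ meets $\pi_vF'$, then $\nu(\pi_v^{-1}A)\lesssim(\diam A)^\alpha$. Summing over a cover of $\pi_vF$ gives the claim.
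\end{proof}

Assume that (ii) holds for some $s>(d-\alpha)/2$. By Lemma \ref{lem:kolm} and invariance under translations in space and time, for every fixed $C$ and all $g\in H_0$,
\begin{equation}\label{eq:weakU}
\Hc\Big(\Big\{y\in B_C(0)\ \Big|\ \sup_{|t|\le C}|U_tg(y)|>a\Big\}\Big)\lesssim\|g\|_{H^s}^2/a^2.
\end{equation}
Let $\gamma$ and $\nu$ be as in Lemma \ref{lem:proj}, and let $R\ge1$. For $f\in L^2$ with $\hat f$ supported in $R/2\le|\xi|\le2R$, put
\[
w(x,t)=\int\hat f(\xi)\,e(x\cdot\xi+tR\phi(\xi/R))\,d\xi,\qquad F=\{z\in[-2,2]^{d+1}\mid|w(z)|>a\}.
\]
We claim that for every $|v|\le1/2$,
\begin{equation}\label{eq:piF}
\Hc(\pi_vF)\lesssim R^{2s}\|f\|_2^2/a^2.
\end{equation}

For $\phi(\xi)=|\xi|^2$, define $g$ by $\hat g(\xi)=\hat f(\xi-Rv/2)$. Completing the square gives $|w(x,t)|=|U_{t/R}g(x-tv)|$. As $\|g\|_{H^s}\lesssim R^s\|f\|_2$, the claim follows from \eqref{eq:weakU}.

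For $\phi(\xi)=|\xi|$, let $\Lambda$ be the Lorentz boost taking $(0,1)$ to a positive multiple of $(v,1)$. It is a symmetric matrix, and $\Lambda^{\pm1}$ have bounded norms. It preserves the cone $\{(\xi,|\xi|)\}$ and the measure $d\xi/|\xi|$ on it. Hence $w(\Lambda(y,t))=U_tg(y)$ for some $g\in H_0$ with $\|g\|_{H^s}\lesssim R^s\|f\|_2$. The spatial part of $\Lambda^{-1}(x,t)$ is $A_v(x-tv)$, where $A_v$ stretches the direction of $v$ by $(1-|v|^2)^{-1/2}$ and fixes its orthogonal complement. Thus $A_v\pi_vF$ lies in the set in \eqref{eq:weakU}, and \eqref{eq:piF} follows again.

By Lemma \ref{lem:proj}, \eqref{eq:piF} and \eqref{eq:kolm},
\[
\int|w|\,d\nu\lesssim R^s\|\nu\|^{1/2}\|f\|_2.
\]
Choose $\hat f(\xi)=\hat\nu(\xi,R\phi(\xi/R))$ on the annulus. Then $\int w\,d\nu=\|f\|_2^2$, and so
\begin{equation}\label{eq:gammadecay}
\int_{1/2\le|\xi|\le2}|\hat\nu(R\xi,R\phi(\xi))|^2\,d\xi=R^{-d}\|f\|_2^2\lesssim R^{2s-d}\|\nu\|
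\end{equation}
for all $\gamma$-measures $\nu$ on $[-2,2]^{d+1}$.

Finally, let $\nu$ be an $\alpha$-measure on $[-1,1]^{d+1}$. Let $\tilde\nu$ be its convolution with the normalized Lebesgue measure on $B_{c/R}(0)$. For a small constant $c$, this changes the modulus of the Fourier transform by a factor between $1/2$ and $1$ at the frequencies in \eqref{eq:decay}. We have $\tilde\nu(B_r(z))\le r^\alpha$, and the density of $\tilde\nu$ is $O(R^{d+1-\alpha})$. Using the first bound for $r\ge1/R$ and the second for $r<1/R$, we see that a constant multiple of $R^{\alpha-\gamma}\tilde\nu$ is a $\gamma$-measure. Applying \eqref{eq:gammadecay} to it gives \eqref{eq:decay} with $\beta=d-2s-(\gamma-\alpha)$. Letting $\gamma\to\alpha$ we get $\beta_\phi(\alpha)\ge d-2s$, which completes the proof of Theorem \ref{thm:decay}.

\section{Lattice points on the cone}\label{sec:cone}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
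Put $n=d-k\ge3$ and
\[
\sigma=\frac{\min\{2\alpha-d-1,\ \alpha-k\}}{n+1}<1.
\]
We may assume that $\sigma>0$, since $2s_\phi(\alpha)\ge d-\alpha$ by definition. By Theorem \ref{thm:decay} it suffices to show that $\beta_\phi(\alpha)\le\alpha-\sigma$. Let $\delta=(1+\sigma)/2\in(1/2,1)$, and for large $R$ put $D=R^\delta$ and $M=R/D$.

Let $P$ be the set of $m\in\Z^n$ such that $|m|$ is an odd integer in $[M,3M/2]$. Then
\begin{equation}\label{eq:count}
\#P\gtrsim M^{n-1}.
\end{equation}
To see this, we use two consequences of the formulas of Hurwitz and Jacobi \cite{G}. If $q$ is odd, then $q^2$ has at least $6q$ representations as a sum of three squares of integers, and $q$ has at least $8q$ representations as a sum of four. The first fact gives \eqref{eq:count} for $n=3$. For $n\ge4$ and odd $q\in[M,3M/2]$, there are $\gtrsim q^{n-4}$ ways to choose $n-4$ even coordinates whose squares sum to at most $q^2/2$. By the second fact, each choice extends to $\gtrsim q^2$ points with $|m|=q$.

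Write $\xi=(\xi',\xi'')$ and $x=(x',x'')$ in $\R^n\times\R^k$. For a small constant $c>0$, let
\[
\Omega=\{\xi\mid|\xi'-Dm|\le c\text{ for some }m\in P,\ |\xi''|\le cR^{1/2}\}.
\]
This set lies in $R/2\le|\xi|\le2R$, and $\lambda(\Omega)\gtrsim M^{n-1}R^{k/2}$. For $\xi\in\Omega$ and the corresponding $m$, we have $\big||\xi|-D|m|\big|\le2c$.

Let $\nu_0$ be the normalized Lebesgue measure on the set of $(x,t)$ with
\[
(x',t)\in\big(D^{-1}\Z^{n+1}\cap[0,1/2]^{n+1}\big)+[0,c/R]^{n+1},\qquad x''\in[0,R^{-1/2}]^k.
\]
The vector $(Dm,D|m|)$ has integer inner product with every point of $D^{-1}\Z^{n+1}$. So on the support of $\nu_0$, for $\xi\in\Omega$, the phase $x\cdot\xi+t|\xi|$ is within $O(c)$ of an integer. We fix $c$ so small that
\begin{equation}\label{eq:large}
|\hat\nu_0(\xi,|\xi|)|\ge1/2\quad\text{for }\xi\in\Omega.
\end{equation}

Counting lattice points in a ball gives
\[
\nu_0(B_r(z))\lesssim
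\begin{cases}
r^{n+1},&R^{-1/2}\le r\le1,\\
r^{d+1}R^{k/2},&D^{-1}\le r\le R^{-1/2},\\
r^kD^{-n-1}R^{k/2},&R^{-1}\le r\le D^{-1},\\
r^{d+1}M^{n+1}R^{k/2},&r\le R^{-1}.
\end{cases}
\]
The right side is continuous in $r$. After division by $r^\alpha$ it is monotone on each of the four intervals, and increasing on the second and the fourth. Its maximum is then attained at $r=1$, $r=R^{-1/2}$ or $r=R^{-1}$, where its values are
\[
1,\qquad R^{(\alpha-n-1)/2},\qquad R^b\quad\text{with }b=\alpha-(n+1)\delta-k/2.
\]
The choice of $\delta$ gives $b=\max\{0,(\alpha-n-1)/2\}$. Hence a constant multiple $\nu$ of $R^{-b}\nu_0$ is an $\alpha$-measure.

If \eqref{eq:decay} holds for some $\beta$, then \eqref{eq:large} gives $\|\nu\|^2R^{-d}\lambda(\Omega)\lesssim R^{-\beta}\|\nu\|$. Letting $R\to\infty$,
\[
d-\beta\ge-b+(n-1)(1-\delta)+k/2=d-\alpha+2\delta-1=d-\alpha+\sigma,
\]
as required.
\end{proof}

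\begin{proof}[Proof of Corollary \ref{cor:wave}]
Let $\alpha_0<d$ be the number \eqref{eq:conj}. We check that, for a suitable $k$, the lower bound in Theorem \ref{thm:wave} exceeds $2s$ at $\alpha=\alpha_0$.

If $3/4<s\le1$, then $\alpha_0=d+2-4s$, and we take $k=d-3$. Since $d-2\ge4\ge4s$, the bound equals
\[
4s-2+\frac{\min\{d+3-8s,\ 5-4s\}}4=3s-\frac34>2s.
\]
If $1<s<(d-1)/4$, then $\alpha_0=d-2s>(d+1)/2$, and we take $k=0$. The bound equals $2s+(2\alpha_0-d-1)/(d+1)>2s$.

The bound is continuous in $\alpha$, so there is $\alpha\in(\alpha_0,d)$ with $(d-\alpha)/2<s<s_\phi(\alpha)$. The last assertion of Theorem \ref{thm:disp} now gives a solution which is unbounded as $t_j\to0$ at all points of a set of dimension at least $\alpha$.
\end{proof}

\end{document}
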